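\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Regularization of Brown measure at every noise level]
{Universal regularization of Brown spectral measure at every noise level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Pp}{{\mathbb{P}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
Let $A$ be an $N\times N$ matrix and let $X$ be a normalized matrix of
i.i.d.\ centered entries with finite variance. We compare the eigenvalue
distribution of $A+\sqrt t\,X$ with the Brown measure of $A+\sqrt t\,c$,
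where $c$ is a free circular element, uniformly in $0<t\le1$. If the
entries have four moments, the error is $O(\ln(N+\|A\|)/N)$, and this is
optimal. As a consequence we obtain \'Sniady's regularization theorem with
a necessary and sufficient condition on the size of the noise, the same
for every law of the entries.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that matrices $A^{(N)}$ converge in $\star$--moments to a
non--commutative random variable $x$. The natural guess for the limit of
their eigenvalue distributions is the Brown measure $\mu_x$. The guess has
recently been confirmed for polynomials in Ginibre matrices \cite{Han} and
in GUE matrices \cite{CKMYZ}, but in general it is wrong: nilpotent Jordan
blocks converge to a Haar unitary.

Following Haagerup, who used matrix Cauchy noise, \'Sniady \cite{Sn}
showed that a small perturbation repairs this. If $G^{(N)}$ is a standard
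Gaussian matrix, then for \emph{some} sequence $t_N\to0$ the eigenvalue
distributions of $A^{(N)}+\sqrt{t_N}\,G^{(N)}$ converge almost surely to
$\mu_x$. His theorem does not say which sequences work, and it gives no
rate.

Later work covers parts of the range of $t$. For fixed $t$ and bounded
$\tr|A^{(N)}|^2$, Tao and Vu \cite{TV10} proved that the Gaussian entries
can be replaced by any entries of finite variance. Polynomially small noise
was studied under regularity or stability assumptions by Guionnet, Wood and
Zeitouni \cite{GWZ} and by Wood \cite{Wo}. The most general result for
small noise that we know of is the deterministic equivalent of Vogel and
Zeitouni \cite{VZ}, which extends \cite{BPZ}. It allows dependent entries,
but the size of the noise must lie between two negative powers of $N$, the
norm of $A$ must be polynomially bounded, and only $o(N/\ln N)$ singular
values may lie below a cut--off. Exponentially small noise has been treated
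for special matrices, such as Jordan blocks \cite{DH} and banded Toeplitz
matrices \cite{Ba}.

In this article we treat all noise levels at once, for all matrices and all
i.i.d.\ centered noise of finite variance, discrete noise included. We show
that the eigenvalue distribution of $A+\sqrt t\,X$ is close to the Brown
measure of $A+\sqrt t\,c$, uniformly in $0<t\leq 1$, as soon as
$\ln(2+\|A\|)=o(N)$. If the entries have four moments, the error is
$O(\ln(N+\|A\|)/N)$ (Theorem \ref{thm:main}). Neither the condition on the
norm nor the rate can be improved (Proposition \ref{prop:sharp}). This
allows us to determine exactly which sequences $t_N$ work in \'Sniady's
theorem (Theorem \ref{thm:reg}). We also show that his non--random
correction can be chosen with only $o(N)$ nonzero entries
(Theorem \ref{thm:sparse}).

The estimate holds on every scale, so for $A=0$ it is a local circular law
in the sense of \cite{BYY}. G\"otze, Naumov and Tikhomirov \cite{GNT}
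proved such a law away from the edge, with $4+\delta$ moments and a loss of
$\ln^5N$, and posed the case $\delta=0$ as an open problem. We need four
moments, include the edge, and lose only $\ln N$ in expectation.

Our method is to compare $|\det(A+\sqrt t\,X-z)|^2$ with its mean. Tao and
Vu used this comparison for upper bounds \cite{TV15}. Han and Song
\cite{HS} recently made it two--sided, with error $o(N)$ in the logarithm,
for diagonal $A$ and for entry laws satisfying a Dini condition which
excludes atoms. They allow general variance profiles, which we do not
consider. Their lower bound comes from a fourth moment estimate and
concentration, while ours rests on two different observations. First, if we
reveal the rows one at a time, then among $m$ hidden rows there is always
one whose influence is at most $1/m$; the sum of these influences is the
factor $\ln N$. Second, if we follow the mean square of the characteristic
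polynomial on a small circle, rather than its value at a point, then even
discrete noise is unlikely to make it very small. No estimate of the least
singular value is needed.

\section{Preliminaries}

\subsection{Fuglede--Kadison determinant and Brown measure}
Let $y$ be an element of a von Neumann algebra with a faithful normal
tracial state $\phi$. We put $\Delta(y)=\exp\phi(\ln|y|)$ and
$$U_y(z,v)=\tfrac12\phi\big(\ln(|y-z|^2+v)\big),\qquad
U_y(z)=U_y(z,0)=\ln\Delta(y-z).$$
The function $U_y(z,v)$ is increasing in $v$ and convex in $\ln v$. The
Brown measure \cite{Br} is the probability measure $\mu_y$, supported in
the spectrum of $y$, such that $U_y(z)=\int\ln|z-\lambda|\,d\mu_y(\lambda)$.
For compactly supported $f\in C^2(\C)$ we have
\begin{equation}\label{eq:green}
\int f\,d\mu_y=\frac1{2\pi}\int\nabla^2f(z)\,U_y(z)\,dz,
\end{equation}
where $dz$ is the area measure. On the algebra $\M_N$ of complex matrices
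we use $\tr=\frac1N\Tr$. Then $U_A(z)=\frac1N\ln|\det(A-z)|$ and $\mu_A$ is
the eigenvalue distribution. We write $\|\cdot\|$ for the operator norm.

\subsection{Convergence of $\star$--moments}
Matrices $A^{(N)}\in\M_N$ converge to $x$ in $\star$--moments if the
normalized trace of every word in $A^{(N)}$ and its adjoint converges to
the trace of the same word in $x$ and $x^\star$. In this case, for every
$v>0$, we have $U_{A^{(N)}}(z,v)\to U_x(z,v)$, boundedly for $z$ in compact
sets. The following lemma, a variant of the usual semicontinuity argument,
shows that the behavior as $v\to0$ is decided by a single number.

\begin{lemma}\label{lem:crit}
Let non--random matrices $A^{(N)}$ converge to $x$ in $\star$--moments. Let
$t_N\ge0$ tend to $0$, put $g_N=U_{A^{(N)}}(\cdot,t_N)$, and let $D$ be a
disc centered at $0$ of radius greater than $\|x\|$. Then
$\limsup\int_Dg_N\le\int_DU_x$, and the following are equivalent:
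\begin{enumerate}
\item[(i)] $\int_Dg_N\to\int_DU_x$;
\item[(ii)] $g_N\to U_x$ in $\Lloc$;
\item[(iii)] $\frac1{2\pi}\nabla^2g_N\to\mu_x$ as distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v>0$ and large $N$ we have $g_N\le U_{A^{(N)}}(\cdot,v)$. Letting
$N\to\infty$ and then $v\to0$, we get $(g_N-U_x)_+\to0$ in $\Lloc$. On a
circle $|z|=\rho>\|x\|$ the mean of $U_x$ is $\ln\rho$, while the mean of
$g_N\ge U_{A^{(N)}}$ is at least $\ln\rho$. Hence $g_N\to U_x$ in $L^1$ on
every annulus centered at $0$ and lying outside $D$. This gives the first
claim and (i)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(iii) is
clear. For (iii)$\Rightarrow$(i), use a test function equal to $|z|^2$
on $D$.
\end{proof}

\subsection{Noise matrices}
Throughout, $\xi$ is a complex random variable with $\E\xi=0$ and
$\E|\xi|^2=1$. We let $W=(\xi_{ij})$ be an $N\times N$ matrix of
independent copies of $\xi$ and put $X=X^{(N)}=W/\sqrt N$. Positive
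constants $C,\kappa$ depend only on the law of $\xi$ and may change from
line to line. We define
$$\omega_m=\E\big[|\xi|^2\min(1,|\xi|^2/m)\big],\qquad
\Lambda_N=\omega_1+\dots+\omega_N.$$
Always $\Lambda_N=o(N)$, and $\Lambda_N\le(1+\ln N)\,\E|\xi|^4$. The
sequence $m\omega_m$ is nondecreasing and $\omega_1\ge\frac34$.

Since $\xi$ is not constant, we can fix $0<a\le\frac12$ such that, for an
independent copy $\xi'$,
\begin{equation}\label{eq:a}
\sup_{w\in\C}\Pp(|\xi-w|<a)\le1-a,\qquad
\Pp\big(a\le\tfrac12|\xi-\xi'|\le a^{-1}\big)\ge a.
\end{equation}

\subsection{Circular element}
By $c$ we denote a circular element of variance $1$ which is $\star$--free
from the other variables under consideration, in particular from $\M_N$.
For every $y$ and $t>0$,
\begin{equation}\label{eq:zhong}
U_{y+\sqrt t\,c}(z)=\max_{v\ge0}\Big(U_y(z,v)-\frac v{2t}\Big).
\end{equation}
This is Zhong's formula \cite[Theorem A and the remark following it]{Zh}.
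There it is stated as the value of the concave function on the right at its
critical point if $\phi(|y-z|^{-2})>1/t$, and at $v=0$ otherwise. Since
$\partial_vU_y\le1/(2v)$, the maximum is attained at some $v\le t$.

\section{Characteristic polynomials of perturbed matrices}
\label{sec:char}

A determinant is affine in each entry, and distinct products of distinct
entries of $W$ are orthonormal. Therefore \emph{the second moments in this
section do not depend on the law of $\xi$}.

\begin{proposition}\label{prop:second}
Let $A\in\M_N$, $t>0$ and $\sigma^2=t/N$. Write
$\det(A^\star A+\sigma^2u)=\sum_kF_ku^k$. Then
\begin{align*}
F&:=\E|\det(A+\sigma W)|^2=\sum_kk!\,F_k,\\
\Theta&:=\Delta(A+\sqrt t\,c)^{2N}=\max_{u\ge0}e^{-u}\sum_kF_ku^k,
\end{align*}
and $\Theta\le F\le4N^{3/2}\Theta$.
\end{proposition}

\begin{proof}
The monomials of $\det(A+\sigma W)$ correspond to bijections between a set
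of $k$ rows and a set of $k$ columns. The coefficient is $\pm\sigma^k$
times the complementary minor of $A$. The Cauchy--Binet formula now gives
the value of $F$, and \eqref{eq:zhong} gives that of $\Theta$. Since
$e^{-u}u^k\le k!$, we have $\Theta\le F$. Taking $u=k$ gives $F_0\le\Theta$
and $k!\,F_k\le e\sqrt k\,\Theta$ for $k\ge1$.
\end{proof}

\begin{lemma}\label{lem:rows}
Let $B$ be obtained from a non--random matrix $Y\in\M_N$ by adding the
$i$-th row of $\sigma W$ to the $i$-th row for each $i$ in a set $S$. Let
$B[i,y]$ be $B$ with its $i$-th row replaced by $y$. There are $w_i\ge0$
such that $\sum_{i\in S}w_i\le\E|\det B|^2$ and
$$\E\big|\det B[i,\sigma y]\big|^2\le w_i|y|^2
\qquad\text{for all }i\in S,\ y\in\C^N.$$
\end{lemma}

\begin{proof}
We may assume that $\xi$ is standard complex Gaussian. For $I\subseteq S$
let $T_I$ be the determinant whose rows in $I$ come from $\sigma W$ and
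whose other rows come from $Y$. For $i\in I$ let $T_I(y)$ be the same
determinant with $\sigma y$ as its $i$-th row. The sums
$$\det B=\sum_{I\subseteq S}T_I,\qquad
\det B[i,\sigma y]=\sum_{I\ni i}T_I(y)$$
are orthogonal. Let $k=|I|$, let $V$ be the volume spanned by the rows of
$Y$ outside $I$, and let $P$ be the projection onto their orthogonal
complement. If $V>0$, then $P$ has rank $k$ and
$$\E|T_I|^2=V^2\sigma^{2k}k!,\qquad
\E|T_I(y)|^2=V^2\sigma^{2k}(k-1)!\,|Py|^2.$$
If $V=0$, both quantities vanish. So we can take
$w_i=\sum_{I\ni i}\E|T_I|^2/|I|$.
\end{proof}

\begin{theorem}\label{thm:key}
Let $N\ge2$, $A\in\M_N$, $\sigma>0$ and
$\ell\ge\max\{1,\ln(N+\|A\|+\sigma)\}$. Put $\theta=a/(72\ell)$,
$$Q=\frac1{2\pi}\int_0^{2\pi}|\det(A+\sigma W-e^{i\vartheta})|^2\,d\vartheta,
\qquad\G=\{\max_{i,j}|\xi_{ij}|\le e^\ell\}.$$
Then $\E\big[(\E Q/Q)^\theta\,1_\G\big]\le C\exp(C\theta\Lambda_N)$.
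\end{theorem}

\begin{proof}
We reveal the rows of $W$ one at a time. Let $M_m$ be the conditional
expectation of $Q$ when $m$ rows are still hidden, so that $M_N=\E Q$ and
$M_0=Q$. All $M_m$ are positive.

Suppose that the set $S$ of hidden rows has $m$ elements. Apply
Lemma \ref{lem:rows} to $A-z$ with the revealed noise added, and average
the weights $w_i$ over $|z|=1$. The averages add up to at most $M_m$. The
next row to be revealed is the first $i\in S$ whose average is at most
$M_m/m$. This choice depends only on the revealed rows, so the hidden rows
remain independent, with their original law.

For $y\in\C^N$ let $B_y$ be the matrix $A+\sigma W$ in which the $i$-th row
of $W$ is replaced by $y$, and the entries of the other hidden rows by
independent uniform signs. Let $\mathcal H$ be the $L^2$ space of these
signs and of a uniform point $z$ of the unit circle, with norm
$\|\cdot\|_2$. Let $n=(n_1,\dots,n_N)$ be the $i$-th column of the adjugate
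of $B_y-z$. It does not depend on $y$, and
\begin{equation}\label{eq:adj}
p_y:=\det(B_y-z)=p_0+\sigma\sum_jy_jn_j,\qquad (B_y-z)\,n=p_y\,\mathbf e_i.
\end{equation}
Since second moments do not depend on the law, $M_{m-1}=\|p_y\|_2^2$ where
$y$ is the $i$-th row of $W$, and $M_m=\|p_0\|_2^2+\sigma^2\|n\|_2^2$.
Denote the entries of this row by $\xi_1,\dots,\xi_N$, and put
$h=p_0/\sqrt{M_m}$ and $v_j=\sigma n_j/\sqrt{M_m}$. Then
\begin{equation}\label{eq:Z}
\begin{gathered}
Z_m:=\frac{M_{m-1}}{M_m}=\Big\|h+\sum_j\xi_jv_j\Big\|_2^2,\qquad
\|h\|_2^2+\sum_j\|v_j\|_2^2=1,\\
\Big\|\sum_jy_jv_j\Big\|_2^2\le\frac{|y|^2}m\quad\text{for all }y\in\C^N.
\end{gathered}
\end{equation}

Let $\G_m=\{\max_j|\xi_j|\le e^\ell\}$. In Section \ref{sec:tech}
(Lemma \ref{lem:step}) we show that, if all entries revealed so far have
modulus at most $e^\ell$, then conditionally on them
\begin{equation}\label{eq:step}
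\E\big[Z_m^{-\theta}1_{\G_m}\big]\le
1+C\theta\,\omega_m\Big(1+\frac{\ln N}m\Big)+\gamma_m,
\end{equation}
where $\gamma_m$ is a summable sequence depending only on the law of $\xi$.
Since $\E Q/Q=\prod_mZ_m^{-1}$ and $\G=\bigcap_m\G_m$, it remains to
multiply these bounds and to note that
$$\ln N\sum_{m\le N}\frac{\omega_m}m\le\sum_{k,m\le N}\frac{\omega_m}{km}
\le3\Lambda_N.$$
Indeed, the terms with $k\le m$ add up to at most $\Lambda_N$, and for
$k>m$ we have $\omega_m/(km)\le\omega_k/m^2$.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm:main}
Let $N\ge2$, $A\in\M_N$ and $t>0$, and let $D$ be the disc with center
$z_0$ and radius $R$. Put
$$L=\ln\Big(N+\frac{\|A-z_0\|+\sqrt t}R\Big),\qquad
\delta=\frac1{\pi R^2}\int_D
\big|U_{A+\sqrt t\,X}-U_{A+\sqrt t\,c}\big|\,dz.$$
Then for every $s\ge1$
$$\Pp\Big(\delta>C\,\frac{\Lambda_N+s(L+s)}N\Big)\le e^{-s}.$$
In particular $\E\delta\le C(\Lambda_N+L)/N$, and $\E\delta\le CL/N$ if
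$\E|\xi|^4<\infty$.
\end{theorem}

By \eqref{eq:green}, for all $f\in C^2(\C)$ supported in $D$ simultaneously,
$$\Big|\int f\,d\mu_{A+\sqrt t\,X}-\int f\,d\mu_{A+\sqrt t\,c}\Big|
\le\tfrac12R^2\,\|\nabla^2f\|_\infty\,\delta.$$
Hence, for an arbitrary sequence $0<t_N\le1$, the difference of the two
measures tends vaguely to zero in probability if
$\ln(2+\|A^{(N)}\|)=o(N)$. It does so almost surely if
$\ln(2+\|A^{(N)}\|)=o(N/\ln N)$. The choice $A=0$, $t=1$,
$R=N^{-\alpha}$ with $\alpha<\frac12$ gives the local circular law
mentioned in the introduction.

\begin{theorem}\label{thm:reg}
Let random matrices $A^{(N)}$ converge almost surely in $\star$--moments to
$x$, and let $X^{(N)}$ be independent of $A^{(N)}$ for each $N$. Let
$t_N>0$, and let $\mu_N$ be the eigenvalue distribution of
$B^{(N)}=A^{(N)}+\sqrt{t_N}\,X^{(N)}$.
\begin{enumerate}
\item[(a)] If $t_N\to t>0$, then $\mu_N\to\mu_{x+\sqrt t\,c}$ weakly,
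almost surely.
\item[(b)] If $t_N\to0$, then almost surely
$U_{B^{(N)}}-U_{A^{(N)}}(\cdot,t_N)\to0$ in $\Lloc$. Let $D$ be a disc
centered at $0$ of radius greater than $\|x\|$. Outside an event of
probability zero, $\mu_N\to\mu_x$ weakly if and only if
\begin{equation}\label{eq:cond}
\int_D\tfrac12\tr\ln\big(|A^{(N)}-z|^2+t_N\big)\,dz\longrightarrow
\int_D\ln\Delta(x-z)\,dz.
\end{equation}
\item[(c)] Some non--random sequence $t_N\to0$ satisfies \eqref{eq:cond}
almost surely. If $t_N\to0$ satisfies \eqref{eq:cond}, then so does every
sequence $t'_N\to0$ with $\ln(1/t'_N)=O(\ln(1/t_N))$.
\end{enumerate}
\end{theorem}

Part (a) is essentially known from \cite{Sn,TV10} and is included for
completeness. Condition \eqref{eq:cond} does not involve $\xi$, so a
sequence which works for one noise works for all of them.

\begin{theorem}\label{thm:sparse}
Let non--random matrices $A^{(N)}$ converge to $x$ in $\star$--moments.
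There are non--random matrices $E^{(N)}$ with $o(N)$ nonzero entries such
that $\|E^{(N)}\|\to0$ and $\mu_{A^{(N)}+E^{(N)}}\to\mu_x$ weakly.
\end{theorem}

The next proposition, proved in Section \ref{sec:sharp}, shows that the
rate in Theorem \ref{thm:main} is attained even for bounded matrices,
bounded noise and one fixed test function. With $K=e^{\epsilon N}$ it shows
that the condition $\ln(2+\|A^{(N)}\|)=o(N)$ cannot be relaxed.

\begin{proposition}\label{prop:sharp}
Let $\xi$ take the values $0,\sqrt2,-\sqrt2$ with probabilities
$\frac12,\frac14,\frac14$. Fix a smooth compactly supported real function
$f$ equal to $|z|^2$ for $|z|\le2$. There is $\kappa>0$ with the following
property. If $N$ is a sufficiently large fourth power and
$2\le K\le(4/3)^N$, then for some $A\in\M_N$ with $\|A\|\le K$ and some
$0<t<1$,
$$\int f\,d\mu_{A+\sqrt t\,c}-\E\int f\,d\mu_{A+\sqrt t\,X}
\ge\kappa\,\frac{\ln(N+K)}N.$$
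\end{proposition}

\begin{example}
We illustrate the theorems on Jordan blocks; compare \cite{DH,GWZ}. Let
$A^{(N)}$ be a direct sum of copies of the nilpotent Jordan block
$\Xi^{(b)}$ of size $b=b_N\to\infty$. The limit $x$ is a Haar unitary. The
matrix $\Xi^{(b)}-z$ differs in one entry from a matrix with singular
values $|\tau-z|$, where $\tau^b=1$. By interlacing, for fixed $|z|<1$ its
$b-1$ largest singular values are at least $1-|z|$ and have product of
order one, so the last one is of order $|z|^b$. For $|z|>1$ all singular
values are at least $|z|-1$. Hence, if $t_N\to0$ and
$t_N^{1/(2b)}\to\rho$, then $U_{A^{(N)}}(z,t_N)\to\ln\max(|z|,\rho)$ in
$\Lloc$, and $\mu_N$ tends to the uniform measure on the circle of radius
$\rho$. The Brown measure is recovered exactly when $\ln(1/t_N)=o(b_N)$.

Since $b_N$ may grow arbitrarily slowly, no sequence $t_N\to0$ works for
all matrices. For the same reason no prescribed rate can replace $o(N)$ in
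Theorem \ref{thm:sparse}: changing $o(N/b_N)$ entries leaves almost all
blocks as nilpotent direct summands.
\end{example}

We do not know whether the positions of the nonzero entries in
Theorem \ref{thm:sparse} can be chosen uniformly at random.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By translation and scaling we may assume that $D$ is the unit disc. We
write $\langle\cdot\rangle$ for the average over $D$ and put
$p(z)=\det(A+\sqrt t\,X-z)$ and $F(z)=\E|p(z)|^2$. By
Proposition \ref{prop:second},
\begin{equation}\label{eq:split}
2N\delta\le\big\langle\ln_+(|p|^2/F)\big\rangle
+\big\langle\ln_+(F/|p|^2)\big\rangle+\ln(4N^{3/2}).
\end{equation}
By Jensen's inequality the exponential of the first term has mean at most
$2$. So this term exceeds $s+1$ with probability at most $e^{-s}$.

For the second term let
$Q(z)=\frac1{2\pi}\int_0^{2\pi}|p(z+e^{i\vartheta}/N)|^2d\vartheta$. If
$\lambda_1,\dots,\lambda_N$ are the roots of $p$, then
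$$|p(z)|^2\le Q(z)\le
|p(z)|^2\exp\Big(\frac2N\sum_j\frac1{|z-\lambda_j|}\Big).$$
In particular $F\le\E Q$. Since $\langle|z-\lambda|^{-1}\rangle\le2$ for
every $\lambda$, we obtain
$$\big\langle\ln_+(F/|p|^2)\big\rangle\le
4+\big\langle\ln_+(\E Q/Q)\big\rangle.$$
For each $z\in D$ apply Theorem \ref{thm:key} to the matrix $N(A-z)$, with
$\sigma=\sqrt{Nt}$ and $\ell=2L+s$. This is allowed because
$N+N\|A-z\|+\sqrt{Nt}\le e^{2L}$. The event $\G$ does not depend on $z$,
and $\Pp(\G^c)\le N^2e^{-2\ell}\le e^{-s}$. Jensen's inequality gives
$$\E\Big[1_\G\exp\big(\theta\langle\ln_+(\E Q/Q)\rangle\big)\Big]
\le1+C\exp(C\theta\Lambda_N).$$
By Markov's inequality,
$\langle\ln_+(\E Q/Q)\rangle\le C(\Lambda_N+s\ell)$ outside an event of
probability $2e^{-s}$. Together with \eqref{eq:split} this proves the tail
bound with $3e^{-s}$ in place of $e^{-s}$, and it suffices to replace $s$
by $s+2$. The bounds on $\E\delta$ follow by integration.
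\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Almost surely $\|A^{(N)}\|^2\le N\tr|A^{(N)}|^2=O(N)$. Apply
Theorem \ref{thm:main} conditionally on $A^{(N)}$, with $s=2\ln N$. By the
Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:reduce}
U_{B^{(N)}}-U_{A^{(N)}+\sqrt{t_N}\,c}\to0\quad\text{in }\Lloc.
\end{equation}
We fix a realization for which \eqref{eq:reduce} holds and the
$\star$--moments converge. We write $u_N(v)=U_{A^{(N)}}(\cdot,v)$ and
$V_N=U_{A^{(N)}+\sqrt{t_N}\,c}$.

(a) Fix $z$. By monotonicity, $u_N(v)\to U_x(z,v)$ uniformly for $v$ in
compact subsets of $(0,\infty)$. Using \eqref{eq:zhong} with a fixed $v>0$
we get $\liminf V_N\ge U_{x+\sqrt t\,c}$. Using
$u_N(v)\le u_N(v+\epsilon)$ we get
$\limsup V_N\le U_{x+\sqrt t\,c}+\epsilon/(2t)$ for every $\epsilon>0$.
Since $\frac12(\ln t_N-1)\le V_N\le u_N(t_N)$, the convergence holds in
$\Lloc$. Now (a) follows from \eqref{eq:reduce} and \eqref{eq:green}.

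(b) For $0<\epsilon<1$, formula \eqref{eq:zhong} gives
$u_N(\epsilon t_N)-\epsilon/2\le V_N\le u_N(t_N)$. Convexity in $\ln v$
gives, for $t_N<1$,
$$0\le u_N(t_N)-u_N(\epsilon t_N)\le
\frac{\ln(1/\epsilon)}{\ln(1/t_N)}\,\big(u_N(1)-u_N(0)\big).$$
The integral of $u_N(1)-u_N(0)$ over a fixed disc is bounded in $N$,
because $u_N(0)$ is an average of functions $\ln|z-\lambda|$. Hence
$V_N-u_N(t_N)\to0$ in $\Lloc$, which proves the first claim. Consequently
$\mu_N-\frac1{2\pi}\nabla^2u_N(t_N)\to0$ as distributions, and the second
claim follows from Lemma \ref{lem:crit}.

(c) Choose $N_1<N_2<\cdots$ such that, with probability at least
$1-2^{-k}$, we have $\int_D|u_N(1/k)-U_x(\cdot,1/k)|\le1/k$ for all
$N\ge N_k$. Then $t_N=1/k$ for $N_k\le N<N_{k+1}$ satisfies
\eqref{eq:cond} almost surely.

Now let $(t_N)$ satisfy \eqref{eq:cond} and let $t'_N\ge t_N^K$ for a
constant $K\geq1$. For fixed $v>0$ and large $N$, convexity gives
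$$u_N(t'_N)\ge u_N(t_N)-
(K-1)\frac{\ln(1/t_N)}{\ln(v/t_N)}\big(u_N(v)-u_N(t_N)\big).$$
Integrate over $D$, let $N\to\infty$, and then let $v\to0$. We get
$\liminf\int_Du_N(t'_N)\ge\int_DU_x$. The opposite inequality is part of
Lemma \ref{lem:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Choose $z_1,z_2,\dots$ so that the pairs $(z_l,U_x(z_l))$ are dense in the
graph of $U_x$ over the set where $U_x$ is finite. Fix $n\ge1$ and
$\epsilon>0$. For $l\le n$ let $k_l$ be the number of singular values of
$A^{(N)}-z_l$ which are at most $\epsilon$. Since $U_x(z_l)$ is finite,
$\limsup_Nk_l/N$ tends to $0$ with $\epsilon$.

By the Cauchy--Binet formula, some minor of $A^{(N)}-z_l$ of order $N-k_l$
has modulus at least $\binom N{k_l}^{-1}$ times the product of the singular
values exceeding $\epsilon$. Match the deleted rows with the deleted
columns. At each position which occurs in one of these $n$ matchings place
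$\epsilon$ times an independent uniform phase. The resulting matrix $E$ has
norm at most $n\epsilon$ and at most $k_1+\dots+k_n$ nonzero entries.

For a uniform phase $\tau$ we have
$\E\ln|\alpha+\beta\tau|=\ln\max(|\alpha|,|\beta|)$. By induction, the mean
of $\ln|\det(A^{(N)}+E-z_l)|$ is at least the logarithm of the modulus of
any coefficient of this polynomial in the phases. The coefficient of the
$l$-th matching gives
$$\E\,U_{A^{(N)}+E}(z_l)\ge
\tr\ln\max\big(|A^{(N)}-z_l|,\epsilon\big)-\frac1N\ln\binom N{k_l}.$$
The first term converges to a limit which is at least $U_x(z_l)$. Choose
$\epsilon=\epsilon_n\le n^{-2}$ so small that
$\limsup_N(k_1+\dots+k_n)/N<1/n$, and let $n$ grow slowly with $N$. Then
$E$ has norm $o(1)$ and $o(N)$ nonzero entries, and the subharmonic
functions $u_N=\E\,U_{A^{(N)}+E}$ satisfy $\liminf u_N(z_l)\ge U_x(z_l)$
for every $l$. Also $u_N\le U_{A^{(N)}}(\cdot,v)+o(1)$ for each $v>0$.

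We use the compactness theorem for subharmonic functions
\cite[Theorem 4.1.9]{Ho}: a sequence which is locally uniformly bounded
above, and does not tend to $-\infty$ locally uniformly, has a subsequence
converging in $\Lloc$ to a subharmonic function $u$, and along this
subsequence $\limsup u_N\le u$ everywhere. In our case any such limit
satisfies $u\le U_x$ almost everywhere and $u(z_l)\ge U_x(z_l)$. By upper
semicontinuity and the choice of the points, $u\ge U_x$ everywhere. Hence
$u_N\to U_x$ in $\Lloc$.

Take $D$ as in Lemma \ref{lem:crit} and choose a realization $E^{(N)}$ with
$\int_DU_{A^{(N)}+E^{(N)}}\ge\int_Du_N$. By H\"older's inequality
$A^{(N)}+E^{(N)}$ converges to $x$ in $\star$--moments, so
Lemma \ref{lem:crit} with $t_N=0$ completes the proof.
\end{proof}

\section{Technical results}\label{sec:tech}

In the first two subsections we keep the notation of the proof of
Theorem \ref{thm:key}. The rows revealed so far are fixed, and their
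entries have modulus at most $e^\ell$. We write $Z=Z_m$.

\subsection{Negative moments}
The idea is that, if $p_y$ is small, then by \eqref{eq:adj} the vector
$n(z)$ is an approximate eigenvector with a varying eigenvalue $z$. Such a
vector cannot stay close to a fixed subspace of small dimension, so $p_y$
depends on many entries of the row in independent directions.

\begin{lemma}\label{lem:neg}
For every $j$ we have
$\E\big[Z^{-2\theta}1_{\G_m}\,\big|\,\xi_j\big]\le C$.
\end{lemma}

\begin{proof}
First, for a polynomial $f$ of degree at most $d$ and every $\lambda\in\C$,
\begin{equation}\label{eq:div}
\|f\|_2\le(d+1)\,\|(z-\lambda)f\|_2.
\end{equation}
Indeed, if $|\lambda|\le1$ and $g=(z-\lambda)f$, then the coefficients
satisfy $f_k=\sum_{s=0}^d\lambda^sg_{k+1+s}$. If $|\lambda|>1$, use
$|z-\lambda|=|\lambda|\,|z-1/\bar\lambda|$ on the unit circle.

Put $V_0=\{0\}\subset\mathcal H$. Inductively, let
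$d_k=\max_j\dist(n_j,V_{k-1})$, let $j_k$ attain the maximum, and let
$V_k=V_{k-1}+\C n_{j_k}$. The sequence $d_k$ is nonincreasing. We claim
that, whenever $\max_j|y_j|\le e^\ell$ and $q\ge1$,
\begin{equation}\label{eq:dich}
\|n\|_2\le e^{6\ell q}\big(\|p_y\|_2+d_q\big).
\end{equation}
Projecting each $n_j$ onto $V_{q-1}$ gives a function with values in a
fixed subspace of $\C^N$ of dimension at most $q-1$. If $P$ is the
orthogonal projection onto this subspace, then
$\|(1-P)n\|_2\le\sqrt N\,d_q$. Let $B'$ be the compression of $B_y$ to the
range of $P$. By \eqref{eq:adj},
$$(B'-z)Pn=P\big(p_y\mathbf e_i-B_y(1-P)n\big).$$
We have $\|B_y\|\le\|A\|+\sigma Ne^\ell\le e^{3\ell}$. Multiply both sides
by the adjugate of $B'-z$, whose norm is at most $(1+e^{3\ell})^{q-1}$ on
the circle. For each value of the signs, remove the linear factors of
$\det(B'-z)$ one at a time using \eqref{eq:div}; all degrees involved are
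below $2N$. We obtain
$$\|Pn\|_2\le\big(2N(1+e^{3\ell})\big)^{q-1}
\big(\|p_y\|_2+e^{3\ell}\sqrt N\,d_q\big),$$
which is trivially true also for $P=0$. This implies \eqref{eq:dich}.

Fix $q$, and from now on let $y=(\xi_1,\dots,\xi_N)$. If
$d_q<\frac12e^{-6\ell q}\|n\|_2$, then
$\|p_y\|_2\ge\frac12e^{-6\ell q}\|n\|_2$ on all of $\G_m$. Otherwise
$d_q>0$, and we use an argument in the spirit of Odlyzko \cite{Od}. Let
$f_1,\dots,f_q$ be the Gram--Schmidt basis of $n_{j_1},\dots,n_{j_q}$. The
coordinate $\langle p_y,f_k\rangle$ does not depend on
$\xi_{j_1},\dots,\xi_{j_{k-1}}$, and it is affine in $\xi_{j_k}$ with slope
$\sigma d_k\ge\sigma d_q$. Integrate out $\xi_{j_1},\xi_{j_2},\dots$ in
turn, skipping $\xi_j$. By \eqref{eq:a},
$$\Pp\big(\|p_y\|_2<a\sigma d_q\,\big|\,\xi_j\big)\le(1-a)^{q-1}.$$
In both cases $\sigma\|n\|_2\le2a^{-1}e^{\ell+6\ell q}\|p_y\|_2$ on $\G_m$,
outside an event of conditional probability at most $(1-a)^{q-1}$. Also, on
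$\G_m$,
$$\sqrt{M_m}\le\|p_0\|_2+\sigma\|n\|_2\le
\|p_y\|_2+(1+\sqrt N\,e^\ell)\,\sigma\|n\|_2.$$
Therefore
$\Pp\big(\G_m\cap\{Z^{-1}>25a^{-2}e^{18\ell q}\}\,\big|\,\xi_j\big)
\le(1-a)^{q-1}$ for every $q\ge1$. Since $36\ell\theta=a/2$, summing over
$q$ proves the lemma.
\end{proof}

\subsection{Revealing one row}
Besides Hoeffding's inequality we use three classical facts, in which
$\varepsilon$ is uniform on $\{-1,1\}^k$.
\begin{itemize}
\item (Talagrand \cite{Ta}) If $g$ is convex and $\lambda$--Lipschitz on
$\mathbb R^k$, then $g(\varepsilon)$ differs from its median by more than
$u$ with probability at most $4e^{-u^2/(16\lambda^2)}$.
\item (Bennett \cite{Be}) A sum of independent centered real variables,
bounded in modulus by $b$ and of total variance at most $v$, exceeds $u$
with probability at most $(ev/(bu))^{u/b}$.
\item (Kleitman \cite{Kl}) If $\alpha_1,\dots,\alpha_k\in\C$ have modulus
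at least $\rho$, then $\sum\varepsilon_j\alpha_j$ lies in a given open disc
of radius $\rho$ with probability at most
$2^{-k}\binom k{\lfloor k/2\rfloor}\le(k+1)^{-1/2}$.
\end{itemize}
To apply them, note that $\xi$ has the law of
$\frac12(\xi+\xi')+\varepsilon\zeta$, where $\zeta=\frac12(\xi-\xi')$ and
$\varepsilon$ is an independent sign. We represent each $\xi_j$ in this way
and call $j$ \emph{active} if $a\le|\zeta_j|\le a^{-1}$. By \eqref{eq:a},
indices are active independently, each with probability at least $a$.

\begin{lemma}\label{lem:step}
Inequality \eqref{eq:step} holds with
$$\gamma_m=Cm^{-3/2}+C\sum_{j\ge1}j^{-1/4}\,\Pp(576|\xi|^2>mj).$$
\end{lemma}

This sequence is summable, because
$\sum_m\Pp(576|\xi|^2>mj)\le576/j$.

\begin{proof}
Let $r_0=a^3/16$ and $\psi(u)=\min(u^2,|u|)$. By Taylor's formula the
expression $1-\theta(r-1)+C\theta\psi(r-1)$ is at least $r^{-\theta}$ for
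$r\ge r_0$, and it is at least $1$ for $r<r_0$. Since $\E Z=1$,
\begin{equation}\label{eq:taylor}
\begin{gathered}
\E\big[Z^{-\theta}1_{\G_m}\big]\le1+C\theta\,\E\psi(Z-1)+\Gamma,\\
\Gamma=\E\big[(Z^{-\theta}-1)\,1_{\G_m\cap\{Z<r_0\}}\big].
\end{gathered}
\end{equation}

By \eqref{eq:Z}, the Gram matrix of the vectors $v_j$ has norm at most
$1/m$ and trace at most $1$. Write
$$Z-1=2\Re\sum_j\xi_j\langle v_j,h\rangle
+\sum_{j\ne k}\xi_j\bar\xi_k\langle v_j,v_k\rangle
+\sum_j\|v_j\|_2^2\,(|\xi_j|^2-1).$$
The first two sums have second moment at most $C/m\le C\omega_m$. In the
last sum split $|\xi_j|^2$ according to whether it exceeds $m$, and center
both parts. The bounded parts give a variance of at most $\omega_m$, and
the other parts give an $L^1$ norm of at most $2\omega_m$. Since
$\psi(u+u')\le4u^2+2|u'|$, we conclude that $\E\psi(Z-1)\le C\omega_m$. It
remains to bound $\Gamma$.

\emph{Case 1: $\sum_j\|v_j\|_2^2\ge\frac12$.}
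As $\sum_j\|v_j\|_2^4\le1/m$, Hoeffding's inequality shows that the sum of
$\|v_j\|_2^2$ over active $j$ is at least $a/4$, except with probability
$e^{-a^2m/8}$. Assume this, and condition on everything but the signs of
the active indices. Then $\sqrt Z$ is a convex function of these signs,
with Lipschitz constant at most $1/(a\sqrt m)$ and with mean square at
least $a^3/4=4r_0$. By Talagrand's inequality its median is at least
$2\sqrt{r_0}-C/\sqrt m$, and so $\Pp(Z<r_0)\le Ce^{-\kappa m}$. The
Cauchy--Schwarz inequality and Lemma \ref{lem:neg} give
$\Gamma\le Cm^{-3/2}$.

\emph{Case 2: $\|h\|_2^2>\frac12$.}
Put $\beta_j=\langle v_j,h\rangle/\|h\|_2$. Then
$$\sqrt Z\ge\Big|\,\|h\|_2+\sum_j\beta_j\xi_j\Big|,\qquad
\sum_j|\beta_j|^2\le\frac1m.$$
Renumber so that $|\beta_j|$ is nonincreasing; then
$|\beta_j|^2\le1/(mj)$. The event $Z<r_0$ forces
$\Re\sum_j\beta_j\xi_j<-\frac12$.

Let $J_j=\{|\beta_j\xi_j|>1/24\}$. The variables
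$\Re(\beta_j\xi_j)1_{J_j^c}$ have total variance at most $1/m$, and their
means add up to at most $24/m$ in modulus. For $m\ge96$, Bennett's
inequality with $b=1/12$ and $u=1/4$ shows that
$$\Pp(Z<r_0\text{ and no }J_j\text{ occurs})\le Cm^{-3};$$
for smaller $m$ this is trivial. The events $J_j$ with $|\beta_j|<N^{-2}$
have total probability at most $CN^{-3}\le Cm^{-3}$. By Cauchy--Schwarz and
Lemma \ref{lem:neg}, all these events contribute at most $Cm^{-3/2}$
to $\Gamma$.

Now let $|\beta_j|\ge N^{-2}$. Apply Kleitman's theorem to the signs of the
active indices smaller than $j$. Their number $k$ satisfies
$\E(k+1)^{-1}\le1/(aj)$, so
$$\Pp\big(Z<a^2|\beta_j|^2\,\big|\,\xi_j\big)\le Cj^{-1/2}.$$
If $Z\ge a^2|\beta_j|^2$, then
$Z^{-\theta}-1\le(N^4/a^2)^\theta-1\le C\theta\ln N$, because
$\theta\ln N\le1$. By the conditional Cauchy--Schwarz inequality and
Lemma \ref{lem:neg}, the event $J_j$ thus contributes to $\Gamma$ at most
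$$C\,\Pp(J_j)\,\big(\theta\ln N+j^{-1/4}\big).$$
Finally, $\Pp(J_j)\le\Pp(576|\xi|^2>mj)$ and
$$\sum_j\Pp(J_j)\le\frac{576}m\,\E\big[|\xi|^2\,1_{\{576|\xi|^2>m\}}\big]
\le\frac{C\omega_m}m.$$
Hence $\Gamma\le C\theta\,\omega_m(\ln N)/m+\gamma_m$, and
\eqref{eq:taylor} gives \eqref{eq:step}.
\end{proof}

\subsection{Optimality of the rate}\label{sec:sharp}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We take $A=\bigoplus_{\alpha=1}^n(w_\alpha+K_0\Xi^{(b)})$, where $N=nb$,
and $t=N\sigma^2$, where $\sigma=r^bK_0^{1-b}$. The parameters are as
follows.
\begin{itemize}
\item If $K\ge N$, let $n=1$, $w_1=0$, $K_0=K$ and $r=1/4$.
\item If $K<N=k^4$, let $n=b=k^2$, $K_0=1$ and $r=1/(8k)$, and let the
$w_\alpha$ form a square grid of spacing $4r$ in $[0,\frac12]^2$.
\end{itemize}
In both cases $\|A\|\le K$, $nr^2\ge1/64$, $b\ge\sqrt N$,
$K_0/r\le(3/2)^b$ and $\ln(K_0/r)\ge\kappa\ln(N+K)$. Put $\eta=b2^{-b}$.

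For $z$ different from all $w_\alpha$ let $G=\sigma(A-z)^{-1}$. If
$d=|z-w_\alpha|$, then the entries of the $\alpha$-th block of $G$ which
are $j$ diagonals away from its corner have modulus $(r/d)^b(d/K_0)^j$, for
$0\le j<b$. A block with $d\ge2r$ therefore has norm at most $\eta$. At
most one block has $d<2r$, and its second singular value is at most
$\sigma/(K_0-d)\le\eta$. So all singular values of $G$ except the first are
at most $\eta$.

Apply Proposition \ref{prop:second} to $A-z$. Here $F_k/F_0$ is the $k$-th
elementary symmetric function of the eigenvalues of $G^\star G$. Thus
$$\Theta\ge e^{-1}F_0(1+\|G\|^2),\qquad
\sum_{k\ge2}k!\,F_k\le CN\eta^2F_0(1+\|G\|^2),$$
and $F\le C\Theta$. With $p=\det(A+\sigma W-z)$, Jensen's inequality gives
$$H(z):=\ln\Theta-\E\ln|p|^2\ge-C.$$

Now let $|z-w_\alpha|\le r/2$, so that $\|G\|\ge2^b$. Let $\xi_*$ be the
entry of $W$ which multiplies the corner entry of the $\alpha$-th block in
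$\Tr GW$. Conditioning on $\xi_*=0$ deletes the monomials containing
$\xi_*$. The remaining monomials of degree one contribute at most
$CF_0(\|G\|^2r^2/K_0^2+N\eta^2)$ to the second moment. Hence
$$\E\big[|p|^2\,\big|\,\xi_*=0\big]\le
C\Theta\big(4^{-b}+r^2/K_0^2+N\eta^2\big)\le C\Theta\,r^2/K_0^2,$$
while $\E[|p|^2\mid\xi_*\ne0]\le2F$. Jensen's inequality on each of these
two events gives $H(z)\ge\ln(K_0/r)-C$.

For $|z|\ge2$ we have $\|G\|\le\eta$, so $\Theta=F_0$ and
$|H(z)|=2\,\big|\E\ln|\det(1+GW)|\big|\le CN^2\eta\le C$. By
\eqref{eq:green}, the difference in the proposition equals
$$\frac1{4\pi N}\int\nabla^2f\cdot H\,dz\ \ge\
\frac{nr^2\ln(K_0/r)}{4N}-\frac CN,$$
where $C$ may depend on $f$. This proves the claim for large $N$.
\end{proof}

\end{document}
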